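\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ep}{\epsilon}
\newcommand{\inner}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\title[Hartshorne's conjecture with torus symmetry]{Hartshorne's conjecture on complete intersections with torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

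\begin{document}

\begin{abstract}
Hartshorne conjectured that a smooth subvariety of $\PP^N$ of dimension larger than $2N/3$ is a complete intersection. We prove this for complex varieties with an effective action of a torus of rank five. For tori of larger rank acting by projective transformations, the constant $2/3$ can be lowered to any constant larger than $1/2$.
\end{abstract}

\maketitle

\bigskip

Every known smooth variety $X^n \subseteq \PP^N$ with $n > 2N/3$ is a complete intersection. When $n = 2N/3$ there are exceptions, notably the Grassmannian $\mathrm{Gr}(2,5) \subseteq \PP^9$ and the ten-dimensional spinor variety in $\PP^{15}$. In 1974, Hartshorne \cite{Hartshorne} conjectured that there are no exceptions above this threshold.

The conjecture is open even in codimension two. It is known when the degree is small compared to the dimension (see Ran \cite{Ran}, Bertram--Ein--Lazarsfeld \cite{BEL}, and the recent papers \cite{Park,Degree}), when $X$ is cut out by few equations (Faltings \cite{Faltings}) or by quadrics (Ionescu--Russo \cite{IR}), and when $X$ is Fano of codimension two (Ballico--Chiantini \cite{BC}). Two of its consequences have been proved in general: linear normality, by Zak \cite{Zak}, and the duality defect conjecture, very recently by Fedorov \cite{Fedorov}.

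One can also ask what happens in the presence of symmetry. For toric and rational homogeneous varieties, the conjecture follows from the Barth--Larsen theorem and from \cite{IR}, respectively. For the companion problem on vector bundles over $\PP^N$, Ilten and S\"uss \cite{IS} proved a splitting theorem in which the rank of the torus grows with the rank of the bundle. Our main theorem requires a rank that depends on neither the dimension nor the codimension. All varieties are complex, and all actions are algebraic.

\begin{main}\label{thm:Hartshorne}
Let $X^n \subseteq \PP^N$ be a smooth, connected projective variety with an effective action of the torus $(\C^*)^d$. Assume one of the following:
	\begin{enumerate}
	\item $n > 2N/3$ and $d \geq 5$.
	\item $n = 2N/3$ and $d \geq 6$.
	\end{enumerate}
Then $X$ is a linear subspace or a quadric hypersurface in a linear subspace. In particular, $X$ is a complete intersection.
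\end{main}

The spinor variety carries an effective action of $(\C^*)^5$. Hence the strict inequality in (a) is necessary, and the rank in (b) is optimal.

A connected reductive group of rank at most four has dimension at most $\dim F_4 = 52$. Theorem \ref{thm:Hartshorne} therefore has the following consequence.

\begin{maincor}\label{cor:reductive}
Hartshorne's conjecture holds for varieties with an effective action of a reductive group of dimension larger than $52$. In particular, it holds in dimensions $n > 52$ for spherical varieties, and for all varieties on which a reductive group has a dense orbit.
\end{maincor}

Our second theorem applies beyond the range of the conjecture. Recall that $X$ is nondegenerate if it lies in no hyperplane.

\begin{main}\label{thm:sqrt}
Let $X^n \subseteq \PP^N$ be a smooth, connected, nondegenerate projective variety of codimension at least two. If $X$ is invariant under a $d$--dimensional torus in $\mathrm{PGL}_{N+1}(\C)$, then
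	\[2n + 1 - N \leq \frac{N+1}{\sqrt{d+1}}.\]
\end{main}

After rounding down the right-hand side, equality holds for both $\mathrm{Gr}(2,5)$ and the spinor variety.

\begin{maincor}\label{cor:half}
Let $0 < \ep < \frac 1 2$, and let $X^n \subseteq \PP^N$ be a smooth, connected projective variety with $n \geq \left(\frac 1 2 + \ep\right) N$. If a torus of rank at least $1/(4\ep^2)$ acts effectively on $X$ by projective transformations, then $X$ is a linear subspace or a quadric hypersurface in a linear subspace.
\end{maincor}

The constant $\frac 1 2$ cannot be lowered, since the Segre varieties $\PP^1 \times \PP^{n-1} \subseteq \PP^{2n-1}$ are toric.

\smallskip

The strategy has an analogue in Riemannian geometry. Wilking \cite{Wilking} studied torus actions in positive curvature by combining a connectedness theorem with bounds for error-correcting codes, applied to the isotropy representation at a fixed point. Amann and Kennard \cite{AK} made this method global. They assembled the representations at several fixed points into one code and used Frankel's theorem to relate these points to one another. For later results in that subject with tori of constant rank, see \cite{KWW,NW}.

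As in \cite{AK}, we consider several fixed points at once. At a fixed point of $X$, the normal representation selects $N - n$ of the $N+1$ homogeneous coordinates, so it defines a binary word of constant weight. The Barth--Larsen theorem takes the place of Frankel's theorem and relates the words at different fixed points. We then estimate second moments, as in the Plotkin and Johnson bounds (see \cite{MS}), over a collection of fixed points chosen by means of John's ellipsoid. This bounds the rank of the torus in terms of the canonical class of $X$, which we control using lines and Zak's theorem on tangencies. These steps suffice for Theorem \ref{thm:sqrt}. To reach rank five, we also study the variety of lines through a point, following the approach of Ionescu and Russo \cite{IR}.

We end with a remark on tori of smaller rank. Hartshorne's conjecture predicts that Theorem \ref{thm:Hartshorne}(a) holds for all $d \geq 1$. If $n \geq 3N/4$, a by-product of our proof is that one nonzero vector field is enough (see Section \ref{sec:sqrt}). For $d \leq 4$ and $2N/3 < n < 3N/4$, we obtain only what Theorem \ref{thm:sqrt} provides.

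\bigskip\section{Preliminaries}\label{sec:prelim}\bigskip

This section proves two estimates, Corollaries \ref{cor:index} and \ref{cor:Johnson}, which bound the same invariant $k$ from below and from above.

Throughout the section, $X \subseteq \PP(V) = \PP^N$ is smooth, connected, and nondegenerate, of dimension $n$ and codimension $c \geq 1$, and we assume $n \geq c + 2$. Here $\PP(V)$ is the space of lines in $V$. We write $H$ for the hyperplane class, $\cN$ for the normal bundle, and $\hat T_x \subseteq V$ for the $(n+1)$--dimensional affine tangent space at $x$. The bundle
	\[E = \cN(-1), \qquad E_x = V/\hat T_x,\]
is globally generated of rank $c$. Its dual is the subbundle of $V^* \otimes \cO_X$ whose fiber at $x$ consists of the equations of the hyperplanes tangent to $X$ at $x$.

We use the following known results.
	\begin{itemize}
	\item (Barth--Larsen \cite{Barth,Larsen}, see \cite[Section 3.2]{Laz}) We have $H^j(\PP^N,X;\Z) = 0$ for $j \leq n - c + 1$. Moreover, $X$ is simply connected and $\Pic(X) = \Z H$.
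	\item (Zak \cite{Zak}, see \cite[Section 3.4]{Laz}) The locus along which a hyperplane is tangent to $X$ has dimension at most $c - 1$. If $n \geq 2c - 1$, then $X$ is linearly normal, that is, $H^0(X,\cO(1)) = V^*$.
	\item (Mori, see \cite[Chapters II and V]{Kollar}) Every point of a Fano $n$--fold lies on a rational curve of anticanonical degree at most $n+1$. If $\ell$ is a line in a smooth projective variety $Y$ and $y \in \ell$, then the family of lines in $Y$ through $y$ has dimension at least $-K_Y \cdot \ell - 2$ at $\ell$.
	\item (Benoist \cite[Th\'eor\`eme 1.6]{Benoist}) A smooth, nondegenerate complete intersection of positive dimension and codimension is preserved by only finitely many projective transformations, unless it is a quadric hypersurface.
	\end{itemize}

By the Barth--Larsen theorem, there is an integer $k$ such that
	\[c_1(E) = kH \quad\text{and hence}\quad -K_X = (n + 1 - k)H.\]
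If $n \geq c+4$, there is also a number $q \in \Q$ such that $2\ch_2(E) = qH^2$ in $H^4(X;\Q)$.

The first lemma involves no group action. Its proof begins with a dimension count familiar from Ein's work on dual varieties \cite{Ein}. The step concerning bundles that are trivial on lines is a variant of an argument of Andreatta and Wi\'sniewski \cite{AW}.

\begin{lemma}\label{lem:index}
If $n \geq c + 2k$, then $k \geq c$. If in addition $k = c$, then $X$ is a complete intersection of $c$ quadrics.
\end{lemma}

\begin{proof}
Since $2(n+1-k) > n+1$, the variety $X$ is Fano, and Mori's theorem shows that every point of $X$ lies on a line. For any line $\ell \subseteq X$, we have $E|_\ell = \bigoplus_{j=1}^c \cO(e_j)$ with $e_j \geq 0$ and $\sum e_j = k$. We claim that every $e_j$ is positive.

If not, then $E^*|_\ell \subseteq V^* \otimes \cO_\ell$ has a nonzero section, so some hyperplane $\lambda$ is tangent to $X$ along $\ell$. Let $Y = \PP(E^*) \subseteq X \times \PP(V^*)$ be the conormal variety, and let $\zeta$ be the hyperplane class of $\PP(V^*)$. Then $Y$ is smooth, and
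	\[-K_Y = c\,\zeta + (n + 1 - 2k)H.\]
The curve $\ell \times \{\lambda\} \subseteq Y$ is a line in the Segre embedding, and its anticanonical degree is $n+1-2k$. Fix $x \in \ell$. The deformations of this line through $(x,\lambda)$ form a family of dimension at least $n - 1 - 2k$. They have $\zeta$--degree zero, so they are of the form $\ell' \times \{\lambda\}$. The lines $\ell'$ sweep out a cone of dimension at least $n - 2k \geq c$ along which $\lambda$ is tangent to $X$. This contradicts Zak's theorem. The claim follows, and with it the inequality $k \geq c$.

Now assume $k = c$, so that $n \geq 3c$. By the claim, the bundle $F = E^*(1)$ is trivial on every line in $X$. We show that $F$ is trivial. The lines through any point of $X$ sweep out a cone of dimension at least $n - c$. Since $2(n-c) \geq N$, any two such cones meet. Fix $x \in X$, and consider the reduced projective scheme
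	\[Z = \{(\ell,z,\ell',y) : \ell,\ell' \subseteq X \text{ are lines},~ x,z \in \ell,~ z,y \in \ell'\}.\]
The map $y \colon Z \to X$ is then surjective. Over the reduced Hilbert scheme of lines, the pullback of $F$ to the universal line is trivial on the fibers, so it is pulled back from the base. Hence the pullbacks of $F$ to $Z$ by $y$, by $z$, and by the constant map $x$ are isomorphic. In particular, $y^*F$ is trivial, so both $F$ and $F^*$ are nef. By \cite[Theorem 1.18]{DPS}, such a bundle has a filtration by subbundles with Hermitian flat quotients. As $X$ is simply connected, these quotients are trivial and $H^1(X,\cO_X) = 0$. Thus $F$ is trivial.

By linear normality, $H^0(X,F) \subseteq V^* \otimes V^*$ is the space of bilinear forms $B$ such that $B(v,w) = 0$ whenever $[v] \in X$ and $w \in \hat T_{[v]}$. For such a form, $B(v,v)$ vanishes on $X$, and differentiating gives $B(w,v) = 0$. Hence $\omega = B - B^t$ is also a section of $F$. The one-form $\omega(v,dv)$ vanishes on the punctured affine cone over $X$, so its exterior derivative does too. This means that the subspaces $\hat T_x$, which have codimension $c$, are $\omega$--isotropic. Consequently, $\omega$ has rank at most $2c \leq n$, and $\PP(\ker\omega)$ meets $X$. A section of a trivial bundle that has a zero vanishes identically, so $\omega = 0$.

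A basis of $H^0(X,F)$ therefore consists of $c$ symmetric forms. They define quadrics that contain $X$ and have independent differentials at each point of $X$. Thus $X$ is a connected component of their scheme-theoretic intersection. An intersection of fewer than $N$ hypersurfaces in $\PP^N$ is connected, so the proof is complete.
\end{proof}

Symmetry gives the opposite inequality. The proof compares the two ends of a general orbit, much as in \cite{Benoist}.

\begin{lemma}\label{lem:orbit}
If infinitely many projective transformations preserve $X$, then $k \leq c$.
\end{lemma}

\begin{proof}
These transformations form a linear algebraic group of positive dimension, which therefore contains a subgroup isomorphic to $\C^*$ or $\C$. In the first case, we represent it by $g(s) = \mathrm{diag}(s^{r_0},\ldots,s^{r_N})$ with $\min r_j = 0$ and $\max r_j = R > 0$, and we set $g'(s) = s^R g(s)^{-1}$. In the second, we represent it by $g(s) = \exp(sA)$ with $A^R \neq 0$, $A^{R+1} = 0$, and $R > 0$, and we set $g'(s) = g(s)^{-1}$. In both cases, $g'$ is polynomial in $s$ of degree at most $R$.

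Let $x = [v] \in X$ be general. Since $X$ is nondegenerate, $g(s)v$ is a polynomial of degree exactly $R$ with no zeros in $\C$. It defines a morphism $f \colon \PP^1 \to X$ with $\deg f^*H = R$. For $\lambda \in E_x^*$, the linear form $\lambda \circ g'(s)$ annihilates $\hat T_{f(s)}$, so it defines a section of $f^*E^* \otimes \cO_{\PP^1}(R)$. These sections span the general fiber. The degree $(c-k)R$ of this bundle is therefore nonnegative.
\end{proof}

\begin{corollary}\label{cor:index}
If $c \geq 2$ and infinitely many projective transformations preserve $X$, then $k \leq c$ and $n + 1 \leq c + 2k$.
\end{corollary}

\begin{proof}
The first inequality is Lemma \ref{lem:orbit}. If the second failed, Lemma \ref{lem:index} would imply that $X$ is a complete intersection, contrary to Benoist's theorem.
\end{proof}

For the rest of the section, let $T \subseteq \mathrm{PGL}(V)$ be a torus of dimension $d \geq 1$ that preserves $X$. Lift the action to $V$, and let $b_0,\ldots,b_N \in \Z^d \subseteq \R^d$ be the weights, listed with multiplicity. Their convex hull $\Delta$ has dimension $d$, since no subtorus of positive dimension acts by scalars. The \emph{weight} of a fixed point $x = [v]$ is the weight of $v$.

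We record a standard fact. Suppose $z = [w] \in \PP(V)$, and $b$ is a vertex of the convex hull of the weights that occur in $w$. Then the component of $w$ of weight $b$ defines a fixed point in the closure of $T \cdot z$, namely the limit of $z$ under a suitable one-parameter subgroup. All weights occur in a general point of $X$, so every vertex of $\Delta$ is the weight of a fixed point in $X$.

For $x \in X^T$, the representation $E_x$ is a quotient of $V$. We can therefore choose a subset $S(x) \subseteq \{0,\ldots,N\}$ with $c$ elements such that the weights of $E_x$ are the $b_j$ with $j \in S(x)$. The complement of $S(x)$ indexes the weights of $\hat T_x$. These subsets are the words of our code, and the next lemma relates them.

\begin{lemma}\label{lem:words}
There exists $\chi \in \R^d$ such that, for all $x \in X^T$ with weight $a$,
	\begin{equation}\label{eqn:first}
	\sum_{j \in S(x)} b_j = \chi - k a.
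	\end{equation}
If $n \geq c+4$, there also exist $\beta \in \R^d$ and $\gamma \in \R^d \otimes \R^d$ such that, for all such $x$,
	\begin{equation}\label{eqn:second}
	\sum_{j \in S(x)} b_j \otimes b_j = q\, a \otimes a + \beta \otimes a + a \otimes \beta + \gamma.
	\end{equation}
\end{lemma}

\begin{proof}
By the Barth--Larsen theorem and the Serre spectral sequence, the equivariant cohomology $H_T^j(\PP^N,X;\Q)$ vanishes for $j \leq n-c+1$. Hence $H_T^j(\PP^N;\Q) \to H_T^j(X;\Q)$ is onto for $j \leq n - c$. The equivariant classes $c_1(E)$ and, if $n \geq c+4$, $2\ch_2(E)$ are thus polynomials of degrees at most one and two in the equivariant hyperplane class, with coefficients in $H^*(BT;\Q)$. Forgetting the action shows that the coefficients of $H$ and $H^2$, respectively, are $k$ and $q$. Now restrict to $x$, where the hyperplane class becomes $-a$.
\end{proof}

If we apply an affine transformation of $\R^d$ to all of the weights, Equations \eqref{eqn:first} and \eqref{eqn:second} continue to hold with the same $k$ and $q$ and with new constants $\chi$, $\beta$, and $\gamma$. By John's theorem on the ellipsoid of least volume containing a convex body (see \cite{John,Ball}), we may therefore assume the following. The polytope $\Delta$ lies in the Euclidean unit ball, and there exist unit vectors $a_1,\ldots,a_m \in \Delta$ and numbers $\nu_i > 0$ such that
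	\begin{equation}\label{eqn:John}
	\sum \nu_i = 1, \qquad \sum \nu_i a_i = 0, \qquad \sum \nu_i\, a_i \otimes a_i = \tfrac 1 d\, \mathrm{Id}.
	\end{equation}
Each $a_i$ is a vertex of $\Delta$, so it is the weight of some $x_i \in X^T$.

We consider the fixed points $x_1,\ldots,x_m$ simultaneously. For a function $f(b,a)$, define the normal and tangential averages
	\[[f]_{\mathrm{nor}} = \sum_i \nu_i \sum_{j \in S(x_i)} f(b_j,a_i), \qquad
	  [f]_{\mathrm{tan}} = \sum_i \nu_i \sum_{j \notin S(x_i)} f(b_j,a_i).\]
Note that $[1]_{\mathrm{nor}} = c$ and $[1]_{\mathrm{tan}} = n+1$. The two functions we need are
	\[t(b,a) = \inner{b,a} \qquad\text{and}\qquad \phi(b,a) = d\inner{b,a}^2 - |b|^2.\]

\begin{lemma}\label{lem:moments}
We have $[t]_{\mathrm{tan}} = -[t]_{\mathrm{nor}} = k$ and $[\phi]_{\mathrm{tan}} = -[\phi]_{\mathrm{nor}}$. If $n \geq c+4$, then $[\phi]_{\mathrm{nor}} = (d-1)q$.
\end{lemma}

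\begin{proof}
By \eqref{eqn:John}, both $\sum_i \nu_i t(b,a_i)$ and $\sum_i \nu_i \phi(b,a_i)$ vanish for every $b$. Hence, for each of $t$ and $\phi$, the two averages add up to zero. Pairing \eqref{eqn:first} at $x_i$ with $a_i$ and averaging gives $[t]_{\mathrm{nor}} = -k$.

For the last claim, set $P_i = d\, a_i \otimes a_i - \mathrm{Id}$, so that $\phi(b,a_i) = \inner{b \otimes b,P_i}$. Pairing \eqref{eqn:second} at $x_i$ with $P_i$ gives
	\[\sum_{j \in S(x_i)} \phi(b_j,a_i) = (d-1)q + 2(d-1)\inner{\beta,a_i} + \inner{\gamma,P_i}.\]
The last two terms average to zero by \eqref{eqn:John}.
\end{proof}

\begin{corollary}\label{cor:Johnson}
The rank of $T$ satisfies $d k^2 \leq c(n+1)$.
\end{corollary}

\begin{proof}
All weights lie in the unit ball, so $\phi \geq d t^2 - 1$ in every term of the averages. Lemma \ref{lem:moments} and the Cauchy--Schwarz inequality give
	\begin{equation}\label{eqn:CS}
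	[\phi]_{\mathrm{nor}} \geq \frac{dk^2}{c} - c, \qquad [\phi]_{\mathrm{tan}} \geq \frac{dk^2}{n+1} - (n+1).
	\end{equation}
The left-hand sides add up to zero, and the right-hand sides add up to
	\[(N+1)\left(\frac{dk^2}{c(n+1)} - 1\right). \qedhere\]
\end{proof}

\bigskip\section{Proof of Theorem A}\label{sec:Hartshorne}\bigskip

We begin with some reductions. Replacing $\PP^N$ by the span of $X$ preserves the hypothesis that (a) or (b) holds, so we may assume that $X$ is nondegenerate. If $X = \PP^N$, we are done. Otherwise $c \geq 1$, and the inequalities $n \geq 2c$ and $n \geq d \geq 5$ imply $n \geq c+2$. Since $\Pic(X) = \Z H$ and $X$ is linearly normal, the torus acts by projective transformations. If $c = 1$, then $X$ is a quadric by Benoist's theorem.

After passing to a subtorus, it remains to derive a contradiction when $c \geq 2$ and either
	\begin{enumerate}
	\item $n \geq 2c+1$ and $d = 5$, or
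	\item $n = 2c$ and $d = 6$.
	\end{enumerate}
We assume this for the rest of the section. Corollaries \ref{cor:index} and \ref{cor:Johnson} give
	\begin{equation}\label{eqn:basic}
	k \leq c, \qquad n + 1 \leq c + 2k, \qquad dk^2 \leq c(n+1).
	\end{equation}

\begin{lemma}\label{lem:numerics}
We have $k < c$, $n \geq c+4$, and $2k+3 \leq n \leq 4k - 2$.
\end{lemma}

\begin{proof}
First, $4k \geq 2(n+1-c) \geq n+2$ because $n \geq 2c$.

In Case (a), $5k^2 \leq c(c+2k)$ rules out $k = c$. Hence $n \geq 2c+1 \geq 2k+3$. Moreover, $c + 2 \leq 2k \leq 2c-2$, so $c \geq 4$ and $n \geq c+4$.

In Case (b), we have $2k \geq c+1$ and $6k^2 \leq c(2c+1)$. These inequalities are incompatible if $c = 2$. If $c \geq 3$, then $6(c-1)^2 > c(2c+1)$, so $k \leq c-2$. Hence $n \geq 2k+4$. Moreover, $c+1 \leq 2k \leq 2c-4$, so $c \geq 5$ and $n \geq c+4$.
\end{proof}

In particular, $q$ is defined, and $X$ is a Fano variety with $\Pic(X) = \Z H$ and index $n+1-k \geq (n+3)/2$. Such a variety is covered by lines, and the lines through a general point $x$ are free. These lines form a smooth, irreducible, nondegenerate variety
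	\[L \subseteq \PP(T_xX) = \PP^{n-1}\]
whose dimension is the index minus two (see Hwang \cite[Theorem 2.5]{Hwang} and also \cite{IR}). Thus $L$ has dimension $p = n-1-k$ and codimension $k$. Let $h$ be its hyperplane class. Let $\pi \colon U \to L$ be the universal line, $e \colon U \to X$ the evaluation map, and $\sigma \subseteq U$ the section that $e$ contracts to $x$.

We use $L$ in two ways. The first is to bound $q$ from below by applying Lemma \ref{lem:index} to $L$. The computation of the canonical class of $L$ in the proof is a special case of a known formula (see Araujo--Castravet \cite{AC}).

\begin{lemma}\label{lem:q}
We have $q \geq n - 3k$.
\end{lemma}

\begin{proof}
Let $\PP^{N-1}$ be the space of all lines in $\PP^N$ through $x$. For $\ell \in L$, consider the exact sequence
	\[0 \to \cN_{\ell/X}(-x) \to \cN_{\ell/\PP^N}(-x) \to \cN|_\ell(-x) \to 0.\]
Since $\ell$ is free, all three terms have vanishing $H^1$. The spaces of sections of the first two are the tangent spaces at $\ell$ of $L$ and of $\PP^{N-1}$. Hence the normal bundle of $L$ in $\PP^{N-1}$ is $\pi_!(e^*\cN(-\sigma))$.

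By the Grothendieck--Riemann--Roch theorem, the class $c_1(\pi_!(e^*W(-\sigma)))$ is a linear function of $\ch_0(W)$, $\ch_1(W)$, and $\ch_2(W)$, for bundles $W$ on $X$. Since $U = \PP(\cO \oplus \cO(-1))$, we have
	\[\pi_!(e^*\cO(r)(-\sigma)) = \cO(1) \oplus \cdots \oplus \cO(r)\]
for $r \geq 0$, and this has first Chern class $\frac 1 2 (r+r^2)h$. By linearity, the cases $r = 0,1,2$ show that
	\[c_1(\pi_!(e^*W(-\sigma))) = \tfrac 1 2 (s_1+s_2)h\]
whenever $c_1(W) = s_1H$ and $2\ch_2(W) = s_2H^2$. For $W = \cN = E(1)$, we have $s_1 = c+k$ and $s_2 = c+2k+q$. Subtracting the contribution $c\,h$ of the normal bundle of $\PP^{n-1}$ in $\PP^{N-1}$, we obtain $c_1(\cN_{L/\PP^{n-1}}) = \frac 1 2(3k+q)h$. Therefore
	\[c_1(\cN_{L/\PP^{n-1}}(-1)) = k'h, \quad\text{where}\quad k' = \tfrac 1 2 (k+q).\]

By Lemma \ref{lem:numerics}, $p \geq k+2$, so Lemma \ref{lem:index} applies to $L$. It shows that $k' \geq k$ or $p + 1 \leq k + 2k'$. In the first case $q \geq k > n-3k$, where the last inequality holds by Lemma \ref{lem:numerics}. In the second case $q \geq p + 1 - 2k = n - 3k$.
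\end{proof}

This is enough to settle the boundary case.

\begin{proof}[Proof of Theorem \ref{thm:Hartshorne}, Case (b)]
Here $n = 2c$ and $d = 6$, so $[\phi]_{\mathrm{nor}} = 5q = -[\phi]_{\mathrm{tan}}$. One of the $n+1$ weights of $\hat T_{x_i}$ is $a_i$ itself, and for this weight $\phi = 5 = 4t+1$. The other $n$ satisfy $\phi \geq 6t^2 - 1 \geq 4t - \frac 5 3$. Averaging gives
	\[5q \leq \tfrac{10}{3}c - 4k - 1.\]
Since $q \geq 2c - 3k$, it follows that $11k > \frac{20}{3}c$, and hence that $k > \frac 3 5 c$. The displayed inequality now gives $5q < \frac{14}{15}c$. On the other hand, \eqref{eqn:CS} gives $5q \geq 6k^2/c - c > \frac{29}{25}c$. This is a contradiction.
\end{proof}

From now on, we assume Case (a). The spinor variety has $(n,c,k,q) = (10,5,3,1)$ and satisfies all of the estimates so far, so we need an argument that uses $n > 2c$ in an essential way. This is our second use of $L$. Call a line $\ell \subseteq X$ \emph{special} if $E|_\ell$ has a summand of degree at least two. The Chern class argument in the next proof goes back to Faltings \cite{Faltings}.

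\begin{lemma}\label{lem:special}
The special lines through any point of $X$ sweep out a closed cone of dimension at least $n - c - 1$.
\end{lemma}

\begin{proof}
A line is special if and only if $H^0(E|_\ell(-2)) \neq 0$, which is a closed condition. By upper semicontinuity of fiber dimension for proper maps, it suffices to show that the special lines through a general point $x$ form a family of dimension at least $n-c-2$.

The sheaf $A = \pi_*(e^*E(-\sigma))$ is a vector bundle on $L$ of rank $k$, with fibers $H^0(E|_\ell(-x))$. Restricting sections to $\sigma$ and twisting by the normal bundle $\cO_L(-1)$ of $\sigma$ defines a map
	\[\psi \colon A(-1) \to E_x \otimes \cO_L.\]
Its kernel at $\ell$ is $H^0(E|_\ell(-2x))$. Thus $\psi$ fails to be injective exactly at the special lines. If this degeneracy locus is nonempty, its codimension is at most $c-k+1$, so its dimension is at least $p - (c-k+1) = n-c-2$, as required.

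Suppose it is empty. Then $E|_\ell \cong \cO(1)^k \oplus \cO^{c-k}$ for all $\ell \in L$. The image of $\psi$ is a subbundle $K$ of rank $k$, and $K_\ell$ is the fiber at $x$ of the subbundle $\cO(1)^k$. Let $Q = (E_x \otimes \cO_L)/K$. Both $K^*$ and $Q$ are globally generated, and their total Chern classes satisfy $c(K)c(Q) = 1$.

Let $i \leq c-k$ and $j \leq k$ be maximal such that $c_i(Q)$ and $c_j(K^*)$ are nonzero in $H^*(L;\Q)$. We claim that $i = 0$. If not, then $c_i(Q)c_j(K^*) = 0$ by maximality. Since $n \geq 2c+1$, we have
	\[2i \leq 2c - 2k \leq n - 1 - 2k = p - k.\]
The Barth--Larsen theorem for $L$ shows that $c_i(Q)$ is a nonzero multiple of $h^i$. The class $c_j(K^*)$ is represented by a nonzero effective cycle of dimension $p - j$, and $p - j \geq i$ because $i + j \leq c \leq p$. Hence the product is nonzero, and the claim follows.

In particular $c_1(Q) = 0$, so the map $\ell \mapsto K_\ell$ from $L$ to the Grassmannian of $E_x$ is constant. Since $k < c$, some nonzero $\lambda \in E_x^*$ annihilates every $K_\ell$. For each $\ell \in L$, the form $\lambda$ then extends to a section of $E^*|_\ell \subseteq V^* \otimes \cO_\ell$, and this section is necessarily constant. Hence the hyperplane $\lambda$ is tangent to $X$ along all lines through $x$. These sweep out a cone of dimension $n - k > c$, which contradicts Zak's theorem.
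\end{proof}

We return to the fixed points $x_i$ and the normalization \eqref{eqn:John}. Special lines force many of the weights of $\hat T_{x_i}$ to lie near $a_i$.

\begin{lemma}\label{lem:near}
For each $i$, at least $n-c$ of the weights $b$ of $\hat T_{x_i}$, counted with multiplicity and including $a_i$, satisfy $|b|^2 \leq 2\inner{b,a_i}$.
\end{lemma}

\begin{proof}
Write $x = x_i$ and $a = a_i$. Since $|a| = 1$, the inequality says that $b$ lies in the closed unit ball centered at $a$. Let $C$ be the cone of special lines through $x$. It is closed and $T$--invariant, and it spans an invariant subspace $W \subseteq \hat T_x$. By Lemma \ref{lem:special}, $\dim W \geq n-c$, and $a$ is a weight of $W$.

Every weight of $W$ occurs in some point of $C$. By the fact recorded before Lemma \ref{lem:words}, it lies in the convex hull of the weights of the fixed points in $C$. It therefore suffices to show that $|b - a| \leq 1$ when $b$ is the weight of a fixed point $y \in C$ with $y \neq x$.

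The line $\ell$ through $x$ and $y$ is special and invariant. Let $r \geq 2$ be the largest degree of a summand of $E|_\ell$. Evaluation embeds $H^0(E|_\ell(-r)) \otimes \cO_\ell(r)$ equivariantly as a subbundle of $E|_\ell$. Hence $E|_\ell$ contains an invariant line subbundle of degree $r$. Its weights $u$ at $x$ and $u'$ at $y$ satisfy $u - u' = r(b-a)$. Both $u$ and $u'$ are weights of $V$, so they lie in the unit ball. Thus $|b-a| \leq 2/r \leq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hartshorne}, Case (a)]
Here $d = 5$, so $[\phi]_{\mathrm{nor}} = 4q = -[\phi]_{\mathrm{tan}}$. Every normal weight satisfies $\phi \geq 5t^2 - 1 \geq -6t - \frac{14}{5}$. Since $[t]_{\mathrm{nor}} = -k$, averaging gives
	\begin{equation}\label{eqn:lower}
	20q \geq 30k - 14c.
	\end{equation}
Using Lemma \ref{lem:near}, we divide the $n+1$ weights of $\hat T_{x_i}$ into three groups:
	\begin{itemize}
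	\item the weight $a_i$, for which $\phi = 4 = 2t+2$;
	\item $n-c-1$ weights for which $\phi \geq 5t^2 - 2t \geq 2t - \frac 4 5$;
	\item the remaining $c+1$ weights, for which $\phi \geq 5t^2 - 1 \geq 2t - \frac 6 5$.
	\end{itemize}
Since $[t]_{\mathrm{tan}} = k$, averaging gives $-4q \geq 2k + 2 - \frac 4 5 (n-c-1) - \frac 6 5 (c+1)$, that is,
	\begin{equation}\label{eqn:upper}
	20q \leq 4n + 2c - 10k - 8.
	\end{equation}
Add five times \eqref{eqn:lower} to eighty times the inequality of Lemma \ref{lem:q}, and compare the result with nine times \eqref{eqn:upper}. We obtain
	\[80n - 70c - 90k \leq 180q \leq 36n + 18c - 90k - 72.\]
Hence $44n \leq 88c - 72$, which contradicts $n > 2c$. This completes the proof of Theorem \ref{thm:Hartshorne}.
\end{proof}

\smallskip\section{Proofs of Theorem C and Corollary D}\label{sec:sqrt}\bigskip

Only Section \ref{sec:prelim} is needed here. Set $\delta = 2n+1-N = n+1-c$.

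We first prove Theorem \ref{thm:sqrt}. It is trivial if $d = 0$ or $\delta \leq 0$. The torus acts effectively on $X$ because $X$ is nondegenerate, so $d \leq n$. This proves the theorem if $\delta = 1$. It also proves it if $\delta = 2$, since then $N+1 = 2n$ and $n \geq 3$. Now assume $d \geq 1$ and $\delta \geq 3$, so that $n \geq c+2$. Corollary \ref{cor:index} gives $\delta \leq 2k$, and Corollary \ref{cor:Johnson} then gives
	\[d\delta^2 \leq 4dk^2 \leq 4c(n+1) = (N+1)^2 - \delta^2.\]
This is the asserted inequality.

Next we prove Corollary \ref{cor:half}. After replacing $\PP^N$ by the span of $X$, we may assume that $X$ is nondegenerate. Then
	\[\delta \geq 2\ep N + 1 \geq 2\ep(N+1) > \frac{N+1}{\sqrt{d+1}},\]
where $d$ is the rank of the torus. By Theorem \ref{thm:sqrt}, $c \leq 1$. If $c = 1$, then $X$ is a quadric by Benoist's theorem.

Finally, we justify the remark on vector fields made in the introduction. Suppose $n \geq 3N/4$ and $H^0(X,TX) \neq 0$. Again we may assume that $X$ is nondegenerate and that $c \geq 1$. Then $n \geq 3c$, so $\Pic(X) = \Z H$ and $X$ is linearly normal. The automorphism group of $X$, which is infinite, therefore consists of projective transformations. If $c \geq 2$, Corollary \ref{cor:index} would give $n + 1 \leq 3c$. Hence $c = 1$, and $X$ is a quadric.

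\begin{thebibliography}{99}

\bibitem{AK} M. Amann and L. Kennard, \emph{On a generalized conjecture of Hopf with symmetry}, arXiv:1402.7255.

\bibitem{AW} M. Andreatta and J. A. Wi\'sniewski, \emph{On manifolds whose tangent bundle contains an ample subbundle}, Invent. Math. 146 (2001).

\bibitem{AC} C. Araujo and A.-M. Castravet, \emph{Polarized minimal families of rational curves and higher Fano manifolds}, Amer. J. Math. 134 (2012).

\bibitem{Ball} K. Ball, \emph{An elementary introduction to modern convex geometry}, in: Flavors of Geometry, Cambridge Univ. Press, 1997.

\bibitem{BC} E. Ballico and L. Chiantini, \emph{On smooth subcanonical varieties of codimension 2 in $\PP^n$, $n \geq 4$}, Ann. Mat. Pura Appl. 135 (1983).

\bibitem{Barth} W. Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970).

\bibitem{Benoist} O. Benoist, \emph{S\'eparation et propri\'et\'e de Deligne--Mumford des champs de modules d'intersections compl\`etes lisses}, J. Lond. Math. Soc. 87 (2013); arXiv:1111.1582.

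\bibitem{BEL} A. Bertram, L. Ein, and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991).

\bibitem{DPS} J.-P. Demailly, T. Peternell, and M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem{Ein} L. Ein, \emph{Varieties with small dual varieties, I}, Invent. Math. 86 (1986).

\bibitem{Faltings} G. Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981).

\bibitem{Fedorov} T. Fedorov, \emph{On smooth projective varieties with positive duality defect}, arXiv:2611.34498.

\bibitem{Hartshorne} R. Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{Hwang} J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes 6 (2001).

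\bibitem{IS} N. Ilten and H. S\"uss, \emph{Equivariant vector bundles on $T$--varieties}, Transform. Groups 20 (2015).

\bibitem{IR} P. Ionescu and F. Russo, \emph{Manifolds covered by lines, defective manifolds and a restricted Hartshorne conjecture}, Amer. J. Math. 135 (2013).

\bibitem{John} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, in: Studies and Essays Presented to R. Courant, Interscience, 1948.

\bibitem{KWW} L. Kennard, M. Wiemeler, and B. Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem{Larsen} M. E. Larsen, \emph{On the topology of complex projective manifolds}, Invent. Math. 19 (1973).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

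\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, 1977.

\bibitem{NW} J. Nienhaus and D. Wulle, \emph{The Hopf conjecture with $T^3$-symmetry}, arXiv:2610.22173.

\bibitem{Degree} \emph{On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357.

\bibitem{Park} J. Park, \emph{Some remarks on smooth projective varieties of small degree and codimension}, arXiv:2405.11933.

\bibitem{Ran} Z. Ran, \emph{On projective varieties of codimension 2}, Invent. Math. 73 (1983).

\bibitem{Wilking} B. Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. 191 (2003).

\bibitem{Zak} F. L. Zak, \emph{Tangents and Secants of Algebraic Varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
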